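\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\aut}{{\rm Aut}}
\newcommand{\ad}{{\rm Ad}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title[Rigidity of elementary linear groups]{Measure equivalence rigidity\\ of elementary linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a finitely generated integral domain of Krull dimension at least two, and let $n\geq 3$.
We prove that every countable group measure equivalent to the elementary group $EL_n(R)$ is virtually isomorphic to it.
This applies to the universal lattices $SL_n(\Z[x_1,\ldots,x_d])$ with $d\geq 1$.
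The same conclusion holds for $SL_n(K)$ whenever $K$ is a countable field which is neither global nor algebraic over a finite field.
The proof rests on a cocycle superrigidity theorem in which no ambient locally compact group appears.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the work of Zimmer \cite{zimmer} and Furman \cite{furman}, measure equivalence recovers from a lattice in a higher rank simple Lie group the ambient group, and nothing more.
Groups which are themselves recovered were discovered by Kida, first among mapping class groups \cite{kida-mcg} and then among amalgamated free products of higher rank lattices \cite{kida}.
Later examples include ${\rm Out}(F_N)$ for $N\geq 3$ \cite{gh} and Higman groups on at least five generators \cite{hh}.
Those proofs use actions on trees or on other negatively curved spaces.
In this paper we show that $SL_n$ itself has this stronger rigidity once the coefficient ring is too large for the group to be arithmetic.
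We begin with the definitions.

\begin{defn}[\cite{gromov}, \cite{kida}]
A {\it coupling} of countable groups $\Gamma$ and $\Lambda$ is a non-zero standard $\sigma$-finite measure space $\Sigma$ with a measure-preserving action of $\Gamma\times\Lambda$ in which each factor acts freely with a fundamental domain of finite measure.
If a coupling exists, the groups are {\it measure equivalent (ME)}.
We call $\Gamma$ {\it ME rigid} if every countable group ME to $\Gamma$ is {\it virtually isomorphic} to it, that is, isomorphic to it up to finite index subgroups and finite normal subgroups.
An ergodic, free, probability-measure-preserving (p.m.p.) action is {\it superrigid} if every such action which is weakly orbit equivalent to it is virtually conjugate to it.
\end{defn}

For a commutative ring $R$, let $EL_n(R)$ be the group generated by the elementary matrices.
If $R$ is a domain with field of fractions $K$, let $PEL_n(R)$ be its image in $PGL_n(K)$.
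The kernel of $EL_n(R)\to PEL_n(R)$ is finite.

\begin{thm}\label{thm-ring}
Let $n\geq 3$, and let $R$ be a Noetherian domain whose field of fractions is finitely generated and is neither finite nor global.
Then $EL_n(R)$ is ME rigid, and every ergodic free p.m.p.\ action of $PEL_n(R)$ is superrigid.
\end{thm}

A finitely generated domain satisfies the hypothesis exactly when its Krull dimension is at least two.
By Suslin's theorem \cite{suslin}, the groups $SL_n(\Z[x_1,\ldots,x_d])$ with $d\geq 1$ and $SL_n(\F_q[x_1,\ldots,x_d])$ with $d\geq 2$ are therefore ME rigid.
The former are Shalom's universal lattices \cite{shalom}.
Theorem \ref{thm-ring} fails for $R=\Z$, since $SL_n(\Z)$ is ME to the cocompact lattices in $SL_n(\mathbb{R})$.
For fields, finite generation is not needed.

\begin{thm}\label{thm-field}
Let $n\geq 3$, and let $K$ be a countable field which is neither global nor algebraic over a finite field.
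Then $SL_n(K)$ is ME rigid.
\end{thm}

This includes $\mathbb{Q}(t)$ and the field of algebraic numbers.
If $K$ is infinite and algebraic over a finite field, then $SL_n(K)$ is amenable and hence ME to $\Z$.

Both theorems come from a description of couplings.
Given a ring homomorphism $\sigma$, we call each of the maps $\gamma\mapsto\sigma(\gamma)$ and $\gamma\mapsto{}^t\!\sigma(\gamma)^{-1}$ on matrices a {\it standard homomorphism} associated with $\sigma$.
For fields $K$ and $K'$, let $\mathcal{I}_n(K,K')$ be the set of isomorphisms $\ad g\circ\pi$ from $PGL_n(K)$ onto $PGL_n(K')$, where $g\in PGL_n(K')$ and $\pi$ is a standard homomorphism associated with an isomorphism from $K$ onto $K'$.

\begin{thm}\label{thm-coupling}
Let $n,m\geq 3$, and let $R$ and $R'$ be countable Noetherian domains with fields of fractions $K$ and $K'$.
Suppose that $K'$ is neither global nor algebraic over a finite field.
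If $\Sigma$ is an ergodic coupling of $PEL_n(R)$ and $PEL_m(R')$, then $n=m$, the fields $K$ and $K'$ are isomorphic, and there is a Borel map $\Psi\colon\Sigma\to\mathcal{I}_n(K,K')$ with
\[\Psi((\gamma,\lambda)\omega)=\ad\lambda\circ\Psi(\omega)\circ\ad\gamma^{-1}\]
for all $\gamma$, $\lambda$ and a.e.\ $\omega$.
\end{thm}

This is a measurable counterpart of the isomorphism theorems of O'Meara \cite{omeara} and Borel--Tits \cite{bt}.
It implies, for instance, that the universal lattices are pairwise not ME.
For global fields the last conclusion is false, as the Haar measure on the adelic group shows.
As far as we know, ME rigidity was not previously known for any of the groups in Theorems \ref{thm-ring} and \ref{thm-field}.

The first half of the proof extends Zimmer's cocycle superrigidity theorem to $EL_n(R)$, for cocycles of dimension at most $n$.
For local fields the result reads as follows.
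Linear representations of these groups, which correspond to a one-point space $X$, were described by Rapinchuk \cite{rapinchuk}.

\begin{thm}\label{thm-local}
Let $R$ be a finitely generated commutative ring, $n\geq 3$, $m\leq n$, and $k$ a local field.
Let $EL_n(R)\acts X$ be an ergodic p.m.p.\ action and $\alpha\colon EL_n(R)\times X\to GL_m(k)$ a Borel cocycle.
Then either $\alpha$ is cohomologous to a cocycle into a compact subgroup, or $m=n$ and the image of $\alpha$ in $PGL_n(k)$ is cohomologous to a standard homomorphism.
\end{thm}

Zimmer's proof uses the Lie group to make subgroups act ergodically.
Here root subgroups need not be ergodic.
Our substitute is Proposition \ref{prop-rep}.
Its proof is inspired by the study of angles between fixed subspaces of Heisenberg groups in \cite{ej}, and by the use of $K_2$ in \cite{kn}.
With it, a count of dimensions shows that the directions in which the cocycle is unbounded on groups of transvections form a projective geometry.

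The second half of the proof shows that the map untwisting the cocycle has countable image.
For $R=\Z[t]$ the reason is the following.
Finitely many evaluations suffice to bound the coefficients of a polynomial of given degree, but they do not suffice for all degrees at once.
We exploit this by comparing the cocycle at two nearby points, in the spirit of Ratner's work on horocycle flows \cite{ratner}.
Since the degree is a valuation with infinite residue field, we need superrigidity over valued fields which are not locally compact.
The final passage from self-couplings to arbitrary couplings is Furman's method, in the form given by Kida \cite{kida}.

\medskip

\noindent{\bf Organization of the paper.}
Section \ref{sec-bundle} treats boundedness of linear cocycles, and Section \ref{sec-rep} treats unitary representations of $EL_n(R)$.
They are combined in Section \ref{sec-super} to obtain cocycle superrigidity.
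Theorem \ref{thm-coupling} is proved in Section \ref{sec-coupling}, Theorems \ref{thm-ring} and \ref{thm-field} in Section \ref{sec-mer}, and Theorem \ref{thm-local} in Section \ref{sec-add}.

\medskip

\noindent{\bf Notation employed throughout the paper.}
Rings are commutative and unital.
We write $E_{ab}$ for the matrix units and put $e_{ab}(r)=1+rE_{ab}$ for $a\neq b$.
For $I\subset R$ we put $T_{ab}(I)=\{e_{ab}(r)\mid r\in I\}$, and we call $T_{ab}=T_{ab}(R)$ a {\it root subgroup}.
A {\it valued field} is a field with an absolute value for which it is complete and has a countable dense subset.
Null sets are ignored.
We use two results on a finitely generated ring $R_0$.
The pair $(EL_2(R_0)\ltimes R_0^2,R_0^2)$ has relative property (T) \cite{shalom}.
The group $EL_n(R_0)$ has property (T) for $n\geq3$, by a theorem of Shalom and Vaserstein (see \cite{ej}).

\section{Measurable vector bundles}\label{sec-bundle}

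We regard linear cocycles as bundles, so that we can pass to subquotients.
The following is in force in Sections \ref{sec-bundle}--\ref{sec-super}.

\medskip

\noindent{\bf Assumption $(\star)$}: $R$ is a countable Noetherian ring, $n\geq 3$, $\Gamma=EL_n(R)$, and $k$ is a valued field.

\subsection{Bounded subbundles}

Let $G$ be a subgroup of $\Gamma$.
A {\it $G$-bundle} $W$ consists of a p.m.p.\ action $G\acts(X,\mu)$, a Borel field $(W_x)_{x\in X}$ of $k$-vector spaces of bounded dimension, and a Borel family of isomorphisms $\alpha(g,x)\colon W_x\to W_{gx}$ satisfying the cocycle identity up to scalars of absolute value one.
A {\it subbundle} is a Borel field of subspaces, whose dimension may vary and may vanish.
Invariant subbundles, the quotients by them, and the dual $W^*$ are $G$-bundles.
Norms and determinants are computed in a Borel field of bases.

A family of real Borel functions $f$ is {\it tight} if $\mu(|f|>C)\to0$ as $C\to\infty$, uniformly in $f$.
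A subset $S$ of $G$ is {\it tight over} $Y\subset X$ if the functions $\|\alpha(s,\cdot)\|$ with $s\in S$ are tight on $Y$.
We omit $Y$ when $Y=X$.
This notion depends neither on the bases nor on the choice of $\mu$ among equivalent invariant measures.
There is a largest such $Y$, denoted by $Y(S)$.
The cocycle identity shows that a product of two tight sets is tight, that $gY(S)=Y(gSg^{-1})$, and that $Y(S)\cap Y(S')=Y(SS')$ for commuting subgroups $S$ and $S'$.

A subgroup $S$ is {\it bounded} on $W$ (over $Y$) if $S\cap SL_n(R_0)$ is tight (over $Y$) for every finitely generated subring $R_0$ of $R$.
Boundedness passes to $S$-invariant subquotients and to the dual.
It also passes to sums of countably many $S$-invariant subbundles: a finite sum is a quotient of the direct sum, and the partial sums stabilize at each point.
There is thus a largest $S$-invariant subbundle $F(S)$ on which $S$ is bounded.
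Dually, there is a smallest $S$-invariant subbundle $I(S)$ such that $S$ is bounded on $W/I(S)$.
We have
\[gF(S)=F(gSg^{-1}),\qquad gI(S)=I(gSg^{-1}),\qquad I(S')\subset I(S)\ \text{ if }S'<S.\]

An {\it extension} of $X$ is a p.m.p.\ $G$-space with an equivariant map into $X$ under which the image measure is absolutely continuous.
Thus non-null invariant subsets count as extensions.

\begin{lem}\label{lem-ext}
The subbundles $F(S)$ and $I(S)$ commute with pullback to an extension.
\end{lem}

\begin{proof}
Let $E$ be an $S$-invariant subbundle over an extension $X'$, on which $S$ is bounded.
Let $\bar E_x$ be the smallest subspace containing $E_{x'}$ for a.e.\ $x'$ above $x$.
Over the relatively independent product of countably many copies of $X'$, the pullback of $\bar E$ is the sum of the copies of $E$.
Hence $S$ is bounded on $\bar E$, and $\bar E\subset F(S)$.
This proves the assertion for $F(S)$, and duality gives it for $I(S)$.
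\end{proof}

\subsection{Simple bundles}

A bundle of constant positive dimension is {\it simple} if over no extension does it have an invariant subbundle which is everywhere non-zero and proper.
Any non-zero bundle has, over some extension, an invariant flag with simple quotients.
Indeed, it suffices to take a flag of maximal length among all extensions.
We call such a flag a {\it composition series}.

The use of seminorms in the next proof follows \cite{bdl}.

\begin{lem}\label{lem-amen}
Let $W$ be a simple $G$-bundle of dimension $m$, and let $N$ be an amenable normal subgroup of $G$.
Then the functions $\|\alpha(s,\cdot)\|\,|\det\alpha(s,\cdot)|^{-1/m}$ with $s\in N$ are tight.
\end{lem}

\begin{proof}
Call an $N$-bundle {\it conformal} if it satisfies this conclusion.
The largest set over which $W$ is conformal is $G$-invariant, and $W$ remains simple over its complement.
It is therefore enough to prove that $W$ is conformal over some extension.

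Let $d$ be the least positive dimension of an $N$-invariant subbundle over an extension of the $N$-space $X$.
Any such subbundle $E$ of dimension $d$ is conformal.
To see this, note that the non-zero seminorms on $k^d$ modulo scaling form a compact metrizable space for pointwise convergence.
By amenability, $E$ has an invariant field of such classes over a further extension.
The kernels are zero by the minimality of $d$.
Hence $N$ acts by similarities for a field of norms.
As $k$ is complete, all norms on $k^d$ are equivalent, and so $E$ is conformal.

A subbundle of dimension $d$ as above gives an $N$-equivariant field $\nu_x$ of probability measures on the set of subspaces of $W_x$ of dimension $d$ or $0$, not concentrated on $0$.
The product of the translates of this field by the elements of $G/N$ is $G$-equivariant.
It defines an extension of the $G$-space $X$ carrying $N$-invariant subbundles $E_c$ with $c\in G/N$, of dimension $d$ or $0$, which $G$ permutes.
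After restricting to the support of their sum, we have $\sum_cE_c=W$ by simplicity.
The minimality of $d$ allows us to divide the base into countably many $N$-invariant pieces, over each of which $W=E_{c_1}\oplus\cdots\oplus E_{c_l}$ for suitable $c_i$.

Put $\chi_c(s,x)=\log|\det(\alpha(s,x)|_{E_c})|$.
Write $c\sim_xc'$ if $x$ belongs to the largest set on which $E_c$ and $E_{c'}$ are non-zero and the functions $(\chi_c-\chi_{c'})(s,\cdot)$ with $s\in N$ are tight.
These equivalence relations depend $G$-equivariantly on $x$.
Where the projection from $E_c$ to $E_{c_i}$ is non-zero, it is an isomorphism, and so $c\sim_xc_i$.
The sums of the $E_c$ over the equivalence classes thus form a direct sum decomposition of $W_x$, whose terms are permuted by $G$.
Choosing one term uniformly defines an extension, so there is only one term.
All the differences $\chi_{c_i}-\chi_{c_j}$ are therefore tight, and $W$ is conformal.
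\end{proof}

\subsection{Unipotent subgroups}

We place $EL_j(R)$ in the upper left corner of $\Gamma$.
For $2\leq j\leq n$, let $N_j$ be the nilpotent group generated by the $T_{ab}$ with $a<b$ and $j<b$, and put $G_j=EL_j(R)\ltimes N_j$.
We have $G_n=\Gamma$, $N_n=\{1\}$, $G_{j-1}<G_j$ and $N_{j-1}=T_{1j}\cdots T_{j-1,j}N_j$.

\begin{lem}\label{lem-unip}
Let $3\leq j\leq n$, and let $W$ be a $G_{j-1}$-bundle on which $N_j$ is bounded.
Then the following assertions hold:
\begin{enumerate}
\item[(i)] If $W$ is simple, then $N_{j-1}$ is bounded on $W$.
\item[(ii)] In general, $W$ has a finite filtration by invariant subbundles on whose successive quotients $N_{j-1}$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\chi=\log|\det\alpha|$ is a real cocycle.
The functions $g\mapsto\int\exp(-t\chi(g,x)^2)\,d\mu(x)$ are positive definite on $G_{j-1}$ and tend pointwise to $1$ as $t\searrow0$.
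By relative property (T), the convergence is uniform on $T_{aj}(R_0)$ for $a<j$ and $R_0$ finitely generated.
Thus $\chi$ is tight on these groups, and Lemma \ref{lem-amen} gives (i).

By (i) and Lemma \ref{lem-ext}, the subbundle $F(N_{j-1})$ is non-zero wherever $W$ is non-zero.
Otherwise the first term of a composition series over the exceptional set would give a contradiction.
Passing to $W/F(N_{j-1})$ and repeating, we obtain (ii).
\end{proof}

\begin{lem}\label{lem-root}
Let $3\leq j\leq n$, and let $W$ be a $G_j$-bundle on which $N_j$ is bounded.
Then the largest set over which $T_{ab}$ is bounded is the same for all distinct $a,b\leq j$, and is $G_j$-invariant.
\end{lem}

\begin{proof}
Fix a finitely generated subring $R_0$ and put $Y_{ab}=Y(T_{ab}(R_0))$.
We show $Y_{12}\subset Y_{13}$.
The ring $R_0$ is Noetherian and has countably many ideals.
For a.e.\ $x$ there is thus a largest ideal $J(x)$ with $x\in Y(T_{13}(J(x)))$.
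Suppose that $Y'=\{x\in Y_{12}\mid J(x)=J\}$ is non-null for some $J$ of infinite index.
By Poincar\'e recurrence, there is $b\in R_0\setminus J$ such that $Y'\cap e_{23}(b)Y'$ is non-null.
Over this set, the commuting groups $T_{12}(R_0)$ and $e_{23}(b)T_{12}(R_0)e_{23}(-b)$ are tight.
Their product contains $T_{13}(bR_0)$, which contradicts $b\notin J$.
Hence $J(x)$ has finite index for a.e.\ $x\in Y_{12}$, and this implies $Y_{12}\subset Y_{13}$.

The same argument applies to any two entries in a common row or column.
All the $Y_{ab}$ therefore coincide, and this set is $EL_j(R_0)$-invariant.
It is also invariant under $N_j\cap SL_n(R_0)$, since this group is tight and is normalized by $T_{ab}(R_0)$.
The lemma follows on intersecting over all $R_0$.
\end{proof}

\section{Unitary representations of elementary groups}\label{sec-rep}

The aim of this section is Corollary \ref{cor-distinct}.
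It says that subbundles invariant under different parabolic subgroups differ almost everywhere, although those subgroups may be far from ergodic.

Let $\Gamma$ act unitarily on a separable Hilbert space $\mathcal{H}$.
Let $Q_{ab}$ be the orthogonal projection onto the closure of the space of vectors fixed by $T_{ab}(I)$ for some ideal $I$ of finite index.
By Assumption $(\star)$, there are countably many such ideals, and the product of two of them has finite index.

\begin{lem}\label{lem-proj}
The projections $Q_{ab}$ and $Q_{cd}$ commute if $(c,d)\neq(b,a)$.
For distinct $a$, $b$, $c$, we have $Q_{ab}Q_{bc}\leq Q_{ac}$.
\end{lem}

\begin{proof}
Projections attached to commuting root subgroups commute.
It thus suffices to consider $Q_{12}$ and $Q_{23}$.
The group $T_{23}$ normalizes each $T_{12}(I)T_{13}(I)$, and so $Q_{23}$ commutes with $Q_{12}Q_{13}$.
It remains to prove $\langle\xi,\eta\rangle=0$ when $Q_{13}\xi=0$, and $\xi$ and $\eta$ are fixed by $T_{12}(I)$ and $T_{23}(I)$, respectively.

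Put $\xi_b=e_{23}(b)\xi$ for $b\in I$, so that $\langle\xi_b,\eta\rangle=\langle\xi,\eta\rangle$.
The vectors $\xi_b$ and $\xi_{b'}$ are fixed by two commuting groups whose product contains $T_{13}((b-b')I)$.
For a character $\chi$ of the additive group $R$, define the ideal $J_\chi=\{c\in R\mid\chi(cI)=1\}$.
If $\nu$ is the spectral measure of $\xi$ for $T_{13}$, then
\[|\langle\xi_b,\xi_{b'}\rangle|\leq\nu(\{\chi\mid b-b'\in J_\chi\}).\]
Since $\chi$ is trivial on $J_\chi I$ and $Q_{13}\xi=0$, the ideal $J_\chi$ has infinite index for $\nu$-a.e.\ $\chi$.
The averages of $\xi_b$ over a F\o lner sequence in $I$ therefore tend to zero in norm.
Hence $\langle\xi,\eta\rangle=0$.
\end{proof}

We recall some facts on the Steinberg group $St_n(A)$, which is defined by generators $x_{ab}(r)$ and the additivity and commutator relations of elementary matrices.
Let $A$ be a product of local rings.
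Then $A$ has stable rank one, and the injective stability theorem of Suslin--Tulenbaev \cite{st} implies that the kernel of $St_n(A)\to EL_n(A)$ is central for $n\geq3$.
By Gaussian elimination, every element of $EL_n(A)$ is a product of a bounded number of elementary matrices.
If $A$ is finite, then $St_n(A)$ is finite, being a perfect central extension of a finite group.

\begin{prop}\label{prop-rep}
Let $D\cup\{(a,b)\}$ be the edge set of a strongly connected directed graph on $\{1,\ldots,n\}$, with $(b,a)\notin D$.
Suppose that a vector $\xi$ fixed by all $T_{cd}$ with $(c,d)\in D$ is not orthogonal to some vector fixed by $T_{ab}$.
Then a finite index subgroup of $\Gamma$ fixes a non-zero vector.
\end{prop}

\begin{proof}
Let $\mathcal{H}_0$ be the intersection of the ranges of all $Q_{cd}$.
By Lemma \ref{lem-proj} and strong connectivity, it contains the non-zero vector $Q_{ab}\xi$.
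For $l\neq c,d$, the group $T_{cd}$ commutes with $Q_{dl}Q_{cl}$ and with $Q_{lc}Q_{ld}$.
It therefore sends $\mathcal{H}_0$ into the range of each of our projections other than $Q_{dc}$, and hence into that of $Q_{dc}\geq Q_{dl}Q_{lc}$ as well.
Thus $\mathcal{H}_0$ is $\Gamma$-invariant.

Decompose $\mathcal{H}_0$ as a direct integral of irreducible representations $\rho$.
In almost every $\rho$, all the $Q_{cd}$ equal the identity.
The maps $r\mapsto\rho(e_{cd}(r))$ then extend strongly continuously to the profinite completion $\hat R$ of the ring $R$, which is a product of local rings.
They define a representation of $St_n(\hat R)$, in which the center acts by scalars.
By the facts recalled above, $\rho(\Gamma)$ lies in a compact set of unitaries up to scalars.
Averaging a rank one projection gives a non-zero compact operator commuting with $\rho(\Gamma)$, so $\rho$ is finite-dimensional.
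Consequently $\rho$ is trivial on all $T_{cd}(I)$ for some ideal $I$ of finite index.

One ideal $I$ works for a non-null set of components.
The normal subgroup generated by the $T_{cd}(I)$ then fixes a non-zero vector.
It has finite index, because the quotient is an image of $St_n(R/I)$.
\end{proof}

When $j$ is fixed and $1\leq i<j$, we denote by $P_i$ the subgroup of $G_j$ generated by $N_j$ and the $T_{ab}$ with $a,b\leq j$, except for those with $b\leq i<a$.
Note that $P_{j-1}=G_{j-1}$.

\begin{cor}\label{cor-distinct}
Let $j\geq3$ and $b\leq i<a\leq j$, and let $W$ be a simple $G_j$-bundle.
Let $E$ be a $P_i$-invariant subbundle and $E'$ a $T_{ab}N_j$-invariant subbundle.
Then $E_x\neq E'_x$ for a.e.\ $x$ such that $E_x$ is non-zero and proper.
\end{cor}

\begin{proof}
Let $\tilde X$ be the set of pairs $(x,L)$, where $L$ is a non-zero proper subspace of the form $(gE)_x$ or $(gE')_x$ with $g\in G_j$.
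It carries the invariant measure given by $\mu$ and the counting measures on the fibers.
The indicator functions of the graphs of $E$ and $E'$ are $N_j$-fixed vectors of $L^2(\tilde X)$.
If the assertion fails, they are not orthogonal.

We apply Proposition \ref{prop-rep} to $EL_j(R)$ acting on the $N_j$-fixed vectors.
For $D$ we take the pairs defining $P_i$, with $(b,a)$ removed.
The graph is strongly connected, since $D$ contains $(b,l)$ and $(l,a)$ for a third index $l$.
We obtain a non-zero vector with finite orbit.
The sum of the squared absolute values of its translates is the density of a finite invariant measure on $\tilde X$.
This extension contradicts simplicity.
\end{proof}

\section{Cocycle superrigidity}\label{sec-super}

We first construct an equivariant family of flags, and then read off a ring homomorphism from it.

\subsection{Construction of flags}

Let $W$ be a $G_j$-bundle.
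Put $U=T_{12}\cdots T_{1j}$ and
\[Z_1=I(UN_j),\qquad Z_i=\sum_{\gamma\in EL_i(R)}\gamma Z_1\quad(2\leq i<j).\]
We define $Z_i^*\subset W^*$ in the same way.
The group $P_1$ normalizes $UN_j$, and $P_i$ is the product of $EL_i(R)$ and a normal subgroup contained in $P_1$.
Hence $Z_i$ and $Z_i^*$ are $P_i$-invariant.
We say that a subgroup is {\it nowhere bounded} if it is bounded over no non-null set.

\begin{prop}\label{prop-flag}
Let $3\leq j\leq n$, and let $W$ be a simple $G_j$-bundle of dimension at most $j$, on which $N_j$ is bounded and $T_{12}$ is nowhere bounded.
Then $\dim W=j$, and at a.e.\ point, at least one of $(Z_i)_{i<j}$ and $(Z_i^*)_{i<j}$ is a complete flag.
\end{prop}

\begin{proof}
The subbundles $Z_1$ and $Z_1^*$ vanish nowhere.
By Corollary \ref{cor-distinct}, the chain $Z_1\subset\cdots\subset Z_{j-1}$ is strictly increasing wherever $Z_{j-1}\neq W$.
The same holds for the dual.
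It therefore suffices to show that the $G_{j-1}$-invariant set where $Z_{j-1}=W$ and $Z^*_{j-1}=W^*$ is null.
We argue by induction on $j$.

Suppose that this set is non-null, and take a composition series for $G_{j-1}$ over an extension of it.
By Lemma \ref{lem-unip} (i), the group $N_{j-1}$ is bounded on each factor.
Since $T_{1j}$ is nowhere bounded on $W$ by Lemma \ref{lem-root}, there are at least two factors.
Either the first or the last factor, say $M$, has dimension at most $j/2<j-1$.

We claim that $T_{12}$ is bounded on $M$.
If $j\geq4$, this follows from the induction hypothesis and Lemma \ref{lem-root}.
If $j=3$, then $M$ has dimension one.
As $T_{12}$ is conjugate to $T_{13}$ in $G_3$, Lemma \ref{lem-unip} (ii) provides a $T_{12}$-invariant filtration of $W$ on whose quotients $T_{12}$ is bounded.
Over each of finitely many $T_{12}$-invariant pieces, $M$ is a subquotient of one of these quotients.
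The claim follows.

The groups $T_{1b}$ with $b<j$ are conjugate in $G_{j-1}$, so $UN_j$ is bounded on $M$.
After dualizing if necessary, we have $M=W/W'$ for a proper $G_{j-1}$-invariant subbundle $W'$.
By Lemma \ref{lem-ext}, it contains the pullback of $Z_1$, and hence that of $Z_{j-1}$.
This is a contradiction.
\end{proof}

\subsection{Construction of a ring homomorphism}

\begin{thm}\label{thm-super}
On Assumption $(\star)$, let $W$ be a simple $\Gamma$-bundle of dimension at most $n$ over an ergodic action.
Then either all root subgroups are bounded on $W$, or $\dim W=n$ and there are a standard homomorphism $\pi$, associated with a ring homomorphism $\sigma\colon R\to k$, and a Borel map $g\colon X\to PGL_n(k)$ such that
\begin{equation}\label{eq-standard}
\alpha(\gamma,x)=g(\gamma x)\pi(\gamma)g(x)^{-1}\quad\text{in }PGL_n(k).
\end{equation}
\end{thm}

\begin{proof}
By Lemma \ref{lem-root} and ergodicity, we may assume that the root subgroups are nowhere bounded.
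Proposition \ref{prop-flag} then applies with $j=n$.

\begin{claim}
Either $(Z_i)$ is a complete flag a.e., or $(Z_i^*)$ is a complete flag a.e.
\end{claim}

\begin{proof}
Put $C=T_{1n}\cdots T_{n-1,n}$.
Let $A_U$ and $A_C$ be the sets where $I(U)$ and $I(C)$ are lines, respectively.
Define $A_U^*$ and $A_C^*$ using $W^*$.
Proposition \ref{prop-flag} gives $A_U\cup A_U^*=X$.
Twisting by the inverse transpose followed by reversal of the indices, we also obtain $A_C\cup A_C^*=X$.
On $A_U\cap A_C$ we have $I(U)=I(T_{1n})=I(C)$.
Since $T_{21}$ normalizes $C$, this set is null by Corollary \ref{cor-distinct}.
Likewise $A_U^*\cap A_C^*$ is null.
It follows that $A_U=A_C^*=X\setminus A_U^*$.
This set is invariant under $P_1$ and $P_{n-1}$, which generate $\Gamma$.
It is thus null or conull, and Proposition \ref{prop-flag} gives the claim.
\end{proof}

Replacing $W$ by $W^*$ composes $\pi$ with the inverse transpose, so we may assume that $(Z_i)$ is a complete flag.
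Let $v_1,\ldots,v_n$ be the standard basis of $R^n$.
For $v=\gamma v_1$, the group $\gamma U\gamma^{-1}$ consists of the maps $w\mapsto w+f(w)v$ with $f$ linear and $f(v)=0$.
Hence the line bundle $\xi(v)=\gamma Z_1$ depends only on $\pm v$, and
\begin{equation}\label{eq-xi}
\xi_{\gamma x}(\gamma v)=\alpha(\gamma,x)\xi_x(v).
\end{equation}

\begin{claim}\label{claim-span}
If $w_1,\ldots,w_n$ are the columns of an element of $\Gamma$, up to order and signs, then the lines $\xi(w_i)$ are independent, and
\[\xi(w_1+a_2w_2+\cdots+a_iw_i)\subset\xi(w_1)+\cdots+\xi(w_i)\quad\text{for all }a_2,\ldots,a_i\in R.\]
\end{claim}

\begin{proof}
By \eqref{eq-xi}, it suffices to prove $Z_i=\xi(v_1)+\cdots+\xi(v_i)$, where $Z_n=W$.
Assume this for some $i<n$, and let $s\in\Gamma$ exchange $v_i$ and $v_{i+1}$ up to sign and fix the other basis vectors.
Where $\xi(v_{i+1})\subset Z_i$, we have $sZ_i=Z_i$.
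As $sZ_i$ is $T_{i+1,i}$-invariant, this happens only on a null set by Corollary \ref{cor-distinct}.
Since $\xi(v_{i+1})\subset Z_{i+1}$, the equality for $i+1$ follows.
\end{proof}

We now follow the classical proof of the fundamental theorem of projective geometry.
Write $[w]$ for the line spanned by a vector $w$.
By Claim \ref{claim-span}, there is a unique $g(x)\in PGL_n(k)$ with $g(x)[v]=\xi_x(v)$ for $v=v_1,\ldots,v_n$ and $v=\sum_lv_l$.
Fix $x$ and identify $W_x$ with $k^n$ through $g(x)$.
For $i\neq j$, define $\sigma_{ij}\colon R\to k$ by $\xi(v_i+av_j)=[v_i+\sigma_{ij}(a)v_j]$.
Applying the claim to $v_i+a_jv_j$ and the $v_l$ with $l\neq i,j$, for each $j$ in turn, we find
\[\xi\Bigl(v_i+\sum_{j\neq i}a_jv_j\Bigr)=\Bigl[v_i+\sum_{j\neq i}\sigma_{ij}(a_j)v_j\Bigr].\]
We have $\sigma_{ij}(0)=0$ and $\sigma_{ij}(1)=1$.
Vectors with two coordinates equal to $1$ show that $\sigma_j=\sigma_{ij}$ does not depend on $i$.
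The claim applied to $(v_i+bv_l)+a(v_j+cv_l)$, with $i$, $j$, $l$ distinct, gives
\[\sigma_l(b+ac)=\sigma_l(b)+\sigma_j(a)\sigma_l(c).\]
All the $\sigma_j$ therefore equal one ring homomorphism $\sigma_x$.
We have shown that $\xi_x(v)=g(x)[\sigma_x(v)]$ whenever $v$ has a coordinate equal to $1$.

Let $\gamma=e_{ij}(r)$ and $h=g(\gamma x)^{-1}\alpha(\gamma,x)g(x)$.
By \eqref{eq-xi}, we have $h[\sigma_x(v)]=[\sigma_{\gamma x}(\gamma v)]$ whenever both $v$ and $\gamma v$ have a coordinate equal to $1$.
Taking $v=v_1,\ldots,v_n$ and $v=\sum_lv_l$, we get $h=\sigma_{\gamma x}(\gamma)$.
Taking $v=v_j+av_i$, we then get $\sigma_x(a)=\sigma_{\gamma x}(a)$.
By ergodicity $\sigma_x$ is constant, and \eqref{eq-standard} follows.
\end{proof}

\section{Reduction of couplings}\label{sec-coupling}

This section is devoted to Theorem \ref{thm-coupling}.
We apply Theorem \ref{thm-super} at many absolute values of $K'$, and compare the results to show that one of the maps $g$ is constant on a non-null set.
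We work in the following setting, which is symmetric in the two groups.

\medskip

\noindent{\bf Assumption $(\dagger)$}: $R$ and $R'$ are countable Noetherian domains whose fields of fractions $K$ and $K'$ are not algebraic over finite fields, $n,m\geq3$, and $\Sigma$ is an ergodic coupling of $\Gamma=PEL_n(R)$ and $\Lambda=PEL_m(R')$.

\medskip

In Theorem \ref{thm-coupling} the condition on $K$ is automatic.
Indeed, $\Lambda$ is non-amenable, hence so is $\Gamma$, and thus $\Gamma$ is not locally finite.

Let $X$ be a fundamental domain for $\Lambda$, with normalized measure $\mu$.
Define the cocycle $\alpha\colon\Gamma\times X\to\Lambda$ and the ergodic action $\Gamma\acts X$ by $\gamma x=(\gamma,\alpha(\gamma,x))x\in X$.
Define $\beta\colon\Lambda\times Y\to\Gamma$ similarly.
A set of finite measure in $\Sigma$ meets almost every $\Gamma$-orbit in a finite set.
Hence $\alpha(\cdot,x)$ is finite-to-one for a.e.\ $x$, and the same holds for $\beta$.

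\begin{lem}\label{lem-fg}
For any finitely generated subring $R_0\subset R$ and any $\eta>0$, there is a finitely generated subring $R_1\subset R'$ such that, for a suitable choice of $X$, we have $\alpha(PEL_n(R_0)\times X_0)\subset PEL_m(R_1)$ for some $PEL_n(R_0)$-invariant set $X_0$ with $\mu(X_0)>1-\eta$.
\end{lem}

\begin{proof}
Put $\Lambda_1=PEL_m(R_1)$.
For $R_1$ large, the indicator function of $X\times\{\Lambda_1\}$ in $L^2(X\times\Lambda/\Lambda_1)$ is almost invariant under $EL_n(R_0)$.
By property (T), it is close to an invariant vector $\zeta$.
Let $X_0$ be the set of $x$ for which exactly one coset $c$ satisfies $|\zeta(x,c)|>1/2$.
We change the fundamental domain so that this coset becomes $\Lambda_1$.
\end{proof}

Changing $X$ replaces $\alpha$ by a cohomologous cocycle.
This affects none of the properties considered below.

\subsection{Places}

By a {\it place} of a countable field we mean an embedding $\tau$ into a valued field $k_\tau$.
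A place of a subfield of $K'$ extends to $K'$ after $k_\tau$ is enlarged.
For $h\in PGL_m(k_\tau)$ we put $|h|_\tau=\|h\|\|h^{-1}\|$, using the operator norm for the maximum norm.
This function is submultiplicative, and it bounds the entries of $h$ when $\det h=1$.

Lifting the values of $\alpha$ to $SL_m(R')$, we obtain for each place $\tau$ of $K'$ an $EL_n(R)$-bundle $W_\tau=X\times k_\tau^m$.
We call $\tau$ {\it bounded} if all root subgroups are bounded on $W_\tau$.
We call it {\it standard} if it is not bounded, $m=n$, and \eqref{eq-standard} holds for $W_\tau$.
The corresponding data are denoted by $g_\tau$, $\pi_\tau$ and $\sigma_\tau$.
In this case $g_\tau$ extends to a map $\Phi_\tau\colon\Sigma\to PGL_n(k_\tau)$ with
\begin{equation}\label{eq-Phi}
\Phi_\tau((\gamma,\lambda)\omega)=\tau(\lambda)\Phi_\tau(\omega)\pi_\tau(\gamma)^{-1}.
\end{equation}

\begin{lem}\label{lem-dich}
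If $m\leq n$, then every place of $K'$ is bounded or standard.
\end{lem}

\begin{proof}
We may assume that $\tau(R')$ is unbounded.
By Theorem \ref{thm-super}, it suffices to show that $W_\tau$ is simple.
Otherwise there is an equivariant field of probability measures on a Grassmannian of non-zero proper subspaces of $k_\tau^m$.
Extending it $\Lambda$-equivariantly to $\Sigma$ and integrating over $\Sigma/\Gamma$, we obtain a $\Lambda$-invariant probability measure on this Grassmannian.
For any subspace $L$, Pl\"ucker coordinates show that $e_{ab}(r)L$ converges, as $|\tau(r)|\to\infty$, to a subspace preserved by $E_{ab}$.
The measure is thus concentrated on subspaces preserved by all $E_{ab}$, which is absurd.
\end{proof}

The next lemma is a variant of the embedding lemmas in \cite{bg} and \cite{ghw}.
The order of the quantifiers is what matters to us.

\begin{lem}\label{lem-places}
Let $R_1$ be a finitely generated domain containing $O=\Z$ or $O=\F_p[s]$, and let $K_1$ be its field of fractions.
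There is a finite set $S_0$ of non-archimedean places of $K_1$ such that, for each $B>0$, there is a finite set $S_1$ of places with the following properties:
\begin{enumerate}
\item[(i)] A subset of $R_1$ is finite if it is bounded by $B$ at each place in $S_0$ and is bounded at each place in $S_1$.
\item[(ii)] If $t\in R_1$ is transcendental over $O$, then $O[t]$ has an infinite subset which is bounded at each place in $S_0\cup S_1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K_0$ be the field of fractions of $O$, and take a normal projective model of $K_1$ over $K_0$.
Let $S_0$ consist of the completions at the prime divisors where one of finitely many generators of $R_1$ has a pole.
These absolute values are trivial on $K_0$.
The elements of $R_1$ bounded by $B$ at $S_0$ have bounded divisors of poles, so they span a finite-dimensional $K_0$-space.
By generic freeness, $R_1[1/N]$ is a free $O[1/N]$-module for some non-zero $N\in O$.
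Those elements therefore lie in a free $O[1/N]$-submodule $M$ of finite rank.

Let $k$ be the completion of $K_0$ at infinity or at a prime dividing $N$.
Since $k/K_0$ is separable, the ring $K_1\otimes_{K_0}k$ is reduced.
A non-zero element of it lies in $K_1\otimes_{K_0}K_2$ for some finitely generated subfield $K_2\subset k$, and is non-zero in the residue field of a minimal prime of that ring.
This residue field embeds over $K_2$ in a finite extension of $k$, because $k$ has infinite transcendence degree over $K_2$.
Hence there are finitely many $K_0$-embeddings of $K_1$ in finite extensions of $k$ which are jointly injective on $M\otimes k$.
Let $S_1$ consist of these embeddings, for all the completions $k$ above.
A subset of $O[1/N]$ which is bounded in each of these completions is finite, and (i) follows.

The module $O+Ot+\cdots+Ot^d$ is bounded at all places of $S_0\cup S_1$ except those above infinity.
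At the latter places it maps into a vector space over the completion of $K_0$ at infinity, whose finite dimension does not depend on $d$.
If $d$ exceeds this dimension, the pigeonhole principle gives an infinite subset with bounded image.
This proves (ii).
\end{proof}

\begin{lem}\label{lem-exist}
We have $m=n$.
For every infinite subset $A$ of a finitely generated subring $R_0$ of $R$, there is a standard place $\tau$ such that $\sigma_\tau(A)$ is unbounded.
\end{lem}

\begin{proof}
Suppose first that $m\leq n$ and that the second assertion fails.
By Lemma \ref{lem-dich}, the functions $|\alpha(e_{12}(r),\cdot)|_\tau$ with $r\in A$ are tight for every place $\tau$.
Apply Lemma \ref{lem-fg}, taking $R_1$ infinite.
Choose $S_0$, then $B$ by tightness, and then $S_1$ as in Lemma \ref{lem-places}.
We obtain a finite set $F\subset\Lambda$ with $\mu(\alpha(e_{12}(r),\cdot)\in F)>1/2$ for all $r\in A$.
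This is impossible, as $\alpha(\cdot,x)$ is finite-to-one.

The ring $R$ has an infinite, finitely generated subring.
Hence a standard place exists, and $m=n$.
The case $m\geq n$ follows by exchanging the two groups.
\end{proof}

We say that a standard place $\tau$ is {\it atomic} if $g_\tau$ is constant on a non-null set.
A field $K'$ as in Theorem \ref{thm-coupling} falls under one of the next two propositions.

\subsection{The transcendental case}

\begin{prop}\label{prop-trans}
On Assumption $(\dagger)$, suppose that $R'$ contains a polynomial ring $O[t]$, where $O=\Z$ or $O=\F_p[s]$.
Then there is an atomic place.
\end{prop}

\begin{proof}
Fix $0<\eta<1/(9n^2)$.
By Lemma \ref{lem-fg} applied to $\beta$, we may assume that $\beta(T_{12}(O[t])\times Y_0)\subset PEL_n(R_0)$ for a non-null set $Y_0$ and a finitely generated subring $R_0\subset R$.
Apply the same lemma to $\alpha$, $R_0$ and $\eta$, obtaining $X_0$ and $R_1\supset O[t]$.
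Take $S_0$ for $R_1$ as in Lemma \ref{lem-places}.
All places of $K_1$ will be extended to $K'$.

Choose $B_0$ so large that the following hold:
\begin{itemize}
\item Outside a set of measure $\eta$, we have $|g_\tau(x)|_\tau\leq B_0$ for all standard $\tau\in S_0$.
\item For each $u=e_{ab}(r)$ with $r\in R_0$, outside a set of measure $\eta$, we have $|\alpha(u,x)|_\tau\leq B_0$ for all bounded $\tau\in S_0$.
\end{itemize}
Take $S_1$ for $B=B_0^2$, and put $S=S_0\cup S_1$.

\begin{claim}
There is an infinite set $A\subset R_0$ such that $\sigma_\tau(A)$ is bounded for every standard $\tau\in S$.
\end{claim}

\begin{proof}
Let $A'\subset O[t]$ be infinite and bounded at $S$.
By \eqref{eq-Phi}, the functions $|\pi_\tau(\beta(e_{12}(b),\cdot))|_\tau$ with $b\in A'$ are tight for each standard $\tau\in S$.
There is thus a set $\Delta\subset PEL_n(R_0)$ with bounded image under all these $\pi_\tau$, such that the measure of $\{y\mid\beta(e_{12}(b),y)\in\Delta\}$ has a positive lower bound for $b\in A'$.
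As $\beta(\cdot,y)$ is finite-to-one, $\Delta$ is infinite.
Let $A$ be the set of entries of the lifts to $EL_n(R_0)$ of its elements.
\end{proof}

Let $\mathcal{U}$ be the set of all $e_{ab}(r)$ with $r\in A$.
For each standard $\tau\in S_0$, choose a congruence subgroup $H_\tau$ of $PGL_n(k_\tau)$ so small that $|\pi_\tau(u)h\pi_\tau(u)^{-1}|_\tau=1$ for all $h\in H_\tau$ and $u\in\mathcal{U}$.
It is open and hence of countable index.
The cosets $g_\tau(x)H_\tau$ determine a countable partition of $X$ into non-null sets $X_1,X_2,\ldots$.
The probability measure
\[\nu=\sum_{l\geq1}\mu(X_l)^{-1}\,\mu|_{X_l}\times\mu|_{X_l}\]
is absolutely continuous with respect to $\mu\times\mu$, and both its marginals equal $\mu$.

Put $\delta_u(x,y)=\alpha(u,x)\alpha(u,y)^{-1}$.
At any standard place we have
\begin{equation}\label{eq-delta}
\tau(\delta_u(x,y))=g_\tau(ux)\,\pi_\tau(u)\varepsilon_\tau\pi_\tau(u)^{-1}\,g_\tau(uy)^{-1},\qquad\varepsilon_\tau=g_\tau(x)^{-1}g_\tau(y).
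\end{equation}
Fix $u\in\mathcal{U}$.
Outside a set of $\nu$-measure $6\eta$, we have $\delta_u\in PEL_n(R_1)$ and $|\delta_u|_\tau\leq B$ for all $\tau\in S_0$.
At each place in $S_1$ the set $\mathcal{U}$ is tight.
Outside a further set of measure $2\eta$, we therefore have a bound on $\delta_u$ at $S_1$ which does not depend on $u$.
By Lemma \ref{lem-places} (i), there is a finite set $F\subset\Lambda$ with
\[\nu(\delta_u\in F)\geq1-8\eta\quad\text{for all }u\in\mathcal{U}.\]

Now let $\tau$ be a standard place with $\sigma_\tau(A)$ unbounded, which exists by Lemma \ref{lem-exist}.
By \eqref{eq-delta}, there is $C>0$ such that
\[\nu\bigl(|\pi_\tau(u)\varepsilon_\tau\pi_\tau(u)^{-1}|_\tau\leq C\bigr)\geq1-9\eta\quad\text{for all }u\in\mathcal{U}.\]
If an invertible matrix $\varepsilon$ does not commute with $E_{ab}$, then $e_{ab}(z)\varepsilon e_{ab}(-z)$ is a non-constant polynomial in $z$ with constant determinant, so its size tends to infinity with $|z|$.
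Hence $\varepsilon_\tau$ commutes with any given $E_{ab}$ with probability at least $1-9\eta$.
By the choice of $\eta$, it is scalar with positive probability.
Thus $g_\tau(x)=g_\tau(y)$ on a set of positive $(\mu\times\mu)$-measure, and $\tau$ is atomic.
\end{proof}

\subsection{The algebraic case}

Here we compare the different extensions of one place.

\begin{prop}\label{prop-alg}
On Assumption $(\dagger)$, suppose that $K'$ is an infinite algebraic extension of a global field.
Then there is an atomic place.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem-fg} to an infinite subring $R_0$ and $\eta<1/(n+2)$.
We take $R_1$ infinite, so that its field of fractions $K_1$ is global.
By Lemma \ref{lem-exist}, there are $r_l\in R_0$ and a place at which the size of $\alpha(e_{12}(r_l),\cdot)$ tends to infinity in measure.
On $X_0$ this is a statement about the restriction of the place to $K_1$.
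Let $k_1$ be the corresponding completion of $K_1$, and let $k$ be its completed algebraic closure.
Choose a countable set $\mathcal{T}$ of $K_1$-embeddings $K'\to k$ containing an extension of each $K_1$-embedding of each finite subextension.
Every $\tau\in\mathcal{T}$ is then standard, with $|\sigma_\tau(r_l)|\to\infty$.

Let $\gamma$ be an element of the elementary group over the prime ring, and put $u(r)=\gamma e_{12}(r)\gamma^{-1}$.
We have $\pi_\tau(u(r))=1+\sigma_\tau(r)E$, where $E$ is $\gamma E_{12}\gamma^{-1}$ or its negative transpose.
By \eqref{eq-standard}, the line spanned by a largest column of $\alpha(u(r_l),u(r_l)^{-1}x)$ converges in measure to $g_\tau(x)\,{\rm im}\,E$.
For $x\in X_0$, this limit is $k_1$-rational and does not depend on $\tau$.
The limits for $u=e_{12}$ and $u=e_{13}$ agree exactly when $\pi_\tau$ involves no transpose, so $E$ does not depend on $\tau$ either.
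The lines ${\rm im}\,E$ include a projective frame.
It follows that on $X_0$ all the $g_\tau$ agree with one map $g\colon X_0\to PGL_n(k_1)$.

We use the following consequence of the separability of $k_1/K_1$.
Let $V$ be a $k_1$-subspace of $M_n(k_1)$, and let $a=\sum_ib_iA_i$, where $A_i\in M_n(K_1)$ and the $b_i\in K'$ are linearly independent over $K_1$.
If $\tau(a)\in kV$ for all $\tau\in\mathcal{T}$, then every $A_i$ lies in $V$.
Indeed, for any linear form $f$ vanishing on $V$, the element $\sum_ib_i\otimes f(A_i)$ of the reduced ring $K'\otimes_{K_1}k_1$ vanishes under all $\tau$, and is therefore zero.

Call $r\in R$ {\it rational} if $\sigma_\tau(r)$ lies in $k_1$ and does not depend on $\tau$.
Suppose that every $r$ is rational.
The observation above, with $V$ a line, shows that $\alpha(\gamma,x)$ lies in $\Lambda_2=\Lambda\cap PGL_n(K_1)$ whenever $\gamma\in\Gamma$ and $x,\gamma x\in X_0$.
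The translates of $(\Gamma\times\Lambda_2)X_0$ by distinct cosets in $\Lambda/\Lambda_2$ are then disjoint.
As $[\Lambda:\Lambda_2]=\infty$, this contradicts the finiteness of the measure of $\Sigma/\Gamma$.

Fix $r$ which is not rational.
Let $u=u(r)$ and $x\in X_0\cap u^{-1}X_0$.
Apply the observation to a lift of $\alpha(u,x)$ and to the plane
\[V=g(ux)(k_1\cdot1+k_1E)g(x)^{-1}.\]
The $A_i$ span $V$, since otherwise $\alpha(u,x)\in PGL_n(K_1)$ and $r$ would be rational.
Thus $V$ is one of countably many planes.
Its matrices of rank one form a line, and their common kernel is $g(x)\ker E$.
This hyperplane therefore takes only countably many values.
Choose $n+1$ elements $\gamma$ for which the hyperplanes $\ker E$ are in general position.
Then $g$ takes only countably many values on a set of measure at least $1-(n+2)\eta>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-coupling}}

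By Lemma \ref{lem-exist} we have $m=n$, and by Propositions \ref{prop-trans} and \ref{prop-alg} there is an atomic place $\tau$.
We identify $K'$ with $\tau(K')$ and drop the subscript $\tau$.
By ergodicity, $\Phi$ takes its values in a single double coset $\Lambda g_0\pi(\Gamma)$.
Lemma 5.6 in \cite{kida} asserts that in this situation $\ker\pi$ is finite, and $\Lambda$ is commensurable with $g_0\pi(\Gamma)g_0^{-1}$.
Non-zero ideals of $R$ are infinite, so $\sigma$ is injective and extends to $K$.
Note that $\pi(\Gamma)=PEL_n(\sigma(R))$.

A finite index subgroup of $EL_n(\sigma(R))$ contains a non-trivial element of each conjugate of $T_{12}$ which is a commutator in that subgroup.
This follows from the relation $[e_{13}(a),e_{32}(b)]=e_{12}(ab)$.
Since commutators are unaffected by scalars, such an element can be chosen so that its conjugate by $g_0$ is a transvection with entries in $K'$.
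Hence the line $g_0[v]$ is $K'$-rational for every $v\in EL_n(\sigma(R))v_1$.
Taking for $v$ the vectors of the standard frame, we get $g_0\in PGL_n(K')$.
Taking $v=v_1+\sigma(r)v_2$, we then get $\sigma(K)\subset K'$.
The symmetric argument gives $K'\subset\sigma(K)$.
By \eqref{eq-Phi}, the map $\Psi(\omega)=\ad\Phi(\omega)\circ\pi$ has the required properties.
\qed

\section{Measure equivalence rigidity}\label{sec-mer}

We pass from self-couplings to couplings with unknown groups.
Following \cite[Definition 3.3]{kida}, a countable subgroup $\Gamma$ of a standard Borel group $G$ is {\it coupling rigid} with respect to $G$ if two conditions hold.
First, every self-coupling of $\Gamma$ has an equivariant Borel map into $G$, where $\Gamma\times\Gamma$ acts on $G$ by left and right multiplication.
Second, the only probability measure on $G$ invariant under conjugation by $\Gamma$ is the point mass at the identity.

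\begin{thm}[{\cite[Theorem 3.5, Lemmas 3.9 and 3.11, Proposition 3.10]{kida}}]\label{thm-kida}
Suppose that $\Gamma$ is coupling rigid with respect to $G$.
Then the following assertions hold:
\begin{enumerate}
\item[(i)] For any coupling $\Sigma$ of $\Gamma$ and a countable group $\Lambda$, there are a homomorphism $\rho\colon\Lambda\to G$ and a Borel map $\Phi\colon\Sigma\to G$ with $\Phi((\gamma,\lambda)\omega)=\gamma\Phi(\omega)\rho(\lambda)^{-1}$.
\item[(ii)] If $G$ is countable, then $\Gamma$ is ME rigid, and every ergodic free p.m.p.\ action of $\Gamma$ is superrigid.
\end{enumerate}
\end{thm}

For a countable field $K$ we put
\[G=\mathcal{I}_n(K,K)=PGL_n(K)\rtimes(\aut(K)\times\Z/2\Z).\]
This is a Polish group in which $\aut(K)$, with the topology of pointwise convergence, is open.

\begin{prop}\label{prop-cr}
Let $n\geq3$, and let $R$ be a countable Noetherian domain whose field of fractions $K$ is neither global nor algebraic over a finite field.
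Then $\Gamma=PEL_n(R)$ is coupling rigid with respect to $G$.
\end{prop}

\begin{proof}
On each ergodic component of a self-coupling, the map $\omega\mapsto\Psi(\omega)^{-1}$ from Theorem \ref{thm-coupling} is equivariant.
By the von Neumann selection theorem, these maps can be chosen to depend measurably on the component (see \cite[Section 3]{fmw}).

Conjugation by $\Gamma$ preserves each of the countable cosets of $PGL_n(K)$.
An invariant probability measure is thus carried by elements which centralize a finite index subgroup of $\Gamma$.
Such an automorphism of $PGL_n(K)$ fixes a non-trivial transvection in each $\Gamma$-conjugate of $T_{12}$.
It involves no transpose, since the transvections in $T_{12}$ and $T_{13}$ have a common center and different fixed hyperplanes.
It is therefore a semilinear projective map fixing $[v]$ for all $v\in EL_n(R)v_1$, and so it is the identity.
\end{proof}

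\begin{proof}[Proof of Theorem \ref{thm-ring}]
Since $K$ is finitely generated, $G$ is countable.
We apply Proposition \ref{prop-cr} and Theorem \ref{thm-kida} (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-field}]
The group $\Gamma=PSL_n(K)$ is simple and is normal in $G$.
Let $\Sigma$ be an ergodic coupling of $\Gamma$ and $\Lambda$, and take $\rho$ and $\Phi$ as in Theorem \ref{thm-kida} (i).
The image of the measure on $\Sigma/\Gamma$ is a finite measure on the Polish group $G/\Gamma$, invariant under right translation by $\Lambda$.
The image of $\Lambda$ in $G/\Gamma$ therefore has compact closure.
Let $H$ be the preimage of this closure in $G$.
By ergodicity, $\Phi$ takes its values in one coset of $H$.
After translating $\Phi$ and conjugating $\rho$, we may assume that it takes its values in $H$.

The group $V=H\cap\aut(K)$ is compact and open in $H$.
As $\Gamma$ acts freely on the countable set $H/V$, each set $\Phi^{-1}(hV)$ has finite measure.
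One of them is non-null, and it is preserved by $\rho^{-1}(V)$.
Hence $\rho^{-1}(V)$ is finite.
Thus $\ker\rho$ is finite and $\rho(\Lambda)$ is discrete.

The field $K$ is algebraic over the fixed field $K_0$ of $V$, so $K_0$ is infinite.
The group $\Gamma_0=PSL_n(K_0)$ commutes with $V$ and has no proper subgroup of finite index.
For each open subgroup $V'$ of $V$, it acts on the countable set $V'\backslash H/\rho(\Lambda)$ and preserves the finite measure coming from $\Sigma/\Lambda$.
It therefore fixes every atom.
Letting $V'$ shrink, we obtain $\Gamma_0h\subset h\rho(\Lambda)$ for $h=\Phi(\omega)$ and a.e.\ $\omega$.
The same holds with $\gamma h$ in place of $h$, for every $\gamma\in\Gamma$.
The conjugates of $\Gamma_0$ generate $\Gamma$, and so $\Gamma<\rho(\Lambda)$.
Finally, $\rho(\Lambda)\cap\Gamma V=\Gamma(\rho(\Lambda)\cap V)$ contains $\Gamma$ with finite index, and $\Gamma V$ has finite index in $H$.
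Hence $[\rho(\Lambda):\Gamma]<\infty$.
\end{proof}

\section{Additional results}\label{sec-add}

Over a local field, Proposition \ref{prop-rep} also turns boundedness of the root subgroups into boundedness of the whole group.
No bounded generation of $EL_n(R)$ is required.
This removes the hypothesis of simplicity from Theorem \ref{thm-super}.

\begin{lem}\label{lem-bg}
Let $R$ be finitely generated, $n\geq3$, and $k$ a local field.
Let $\alpha$ be a cocycle of an ergodic p.m.p.\ action of $EL_n(R)$, with values in $H=GL_m(k)$.
If all root subgroups are bounded, then $\alpha$ is cohomologous to a cocycle into a compact subgroup.
\end{lem}

\begin{proof}
Consider the representation on $L^2(X\times H)$ given by the skew product.
Every tight subgroup $S$ fixes an a.e.\ positive vector.
Indeed, the $S$-fixed vectors are stable under absolute values and right translations, so their common zero set has the form $Y\times H$ with $Y$ invariant.
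If $Y$ were non-null, then for a large compact set $C$, tightness would give a positive lower bound for $\langle s1_{Y\times C},1_{Y\times C}\rangle$ with $s\in S$.
This would yield a non-zero fixed vector supported on $Y\times H$.

We apply this to $T_{n1}$ and to the upper unitriangular group, which is a finite product of root subgroups.
By Proposition \ref{prop-rep} there is a non-zero vector with finite orbit.
Summing the absolute values of its translates, we get a non-zero invariant vector.
As in the proof of \cite[Theorem 9.1.1]{zimmer}, such a vector gives a reduction of $\alpha$ to a compact subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Let $W$ be the bundle defined by $\alpha$.
If $W$ is simple, we apply Theorem \ref{thm-super} and Lemma \ref{lem-bg}.
Otherwise we take a composition series over an ergodic extension.
Its factors have dimension less than $n$, so the root subgroups are bounded on them by Proposition \ref{prop-flag} and Lemma \ref{lem-root}.
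By Lemma \ref{lem-bg}, the extended cocycle reduces to a block triangular group with compact diagonal blocks.
This group is amenable.
Since $EL_n(R)$ has property (T), the cocycle reduces further to a compact group \cite[Theorem 9.1.1]{zimmer}.
Thus $EL_n(R)$ is tight on $W$, and Lemma \ref{lem-bg} applies to $\alpha$ itself.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bdl} U. Bader, B. Duchesne and J. L\'ecureux, Almost algebraic actions of algebraic groups and applications to algebraic representations, Groups Geom. Dyn. 11 (2017), 705--738.

\bibitem{bt} A. Borel and J. Tits, Homomorphismes ``abstraits'' de groupes alg\'ebriques simples, Ann. of Math. (2) 97 (1973), 499--571.

\bibitem{bg} E. Breuillard and T. Gelander, A topological Tits alternative, Ann. of Math. (2) 166 (2007), 427--474.

\bibitem{ej} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, Invent. Math. 179 (2010), 303--347.

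\bibitem{fmw} D. Fisher, D. W. Morris and K. Whyte, Nonergodic actions, cocycles and superrigidity, New York J. Math. 10 (2004), 249--269.

\bibitem{furman} A. Furman, Gromov's measure equivalence and rigidity of higher rank lattices, Ann. of Math. (2) 150 (1999), 1059--1081.

\bibitem{gromov} M. Gromov, Asymptotic invariants of infinite groups, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{ghw} E. Guentner, N. Higson and S. Weinberger, The Novikov conjecture for linear groups, Publ. Math. Inst. Hautes \'Etudes Sci. 101 (2005), 243--268.

\bibitem{gh} V. Guirardel and C. Horbez, Measure equivalence rigidity of ${\rm Out}(F_N)$, arXiv:2103.03696.

\bibitem{hh} C. Horbez and J. Huang, Measure equivalence rigidity among the Higman groups, arXiv:2206.00884.

\bibitem{kn} M. Kassabov and N. Nikolov, Universal lattices and property tau, Invent. Math. 165 (2006), 209--224.

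\bibitem{kida-mcg} Y. Kida, Measure equivalence rigidity of the mapping class group, Ann. of Math. (2) 171 (2010), 1851--1901.

\bibitem{kida} Y. Kida, Rigidity of amalgamated free products in measure equivalence, J. Topol. 4 (2011), 687--735.

\bibitem{omeara} O. T. O'Meara, The automorphisms of the linear groups over any integral domain, J. Reine Angew. Math. 223 (1966), 56--100.

\bibitem{rapinchuk} I. A. Rapinchuk, Linear representations of Chevalley groups over commutative rings, Proc. Lond. Math. Soc. (3) 102 (2011), 951--983.

\bibitem{ratner} M. Ratner, Horocycle flows, joinings and rigidity of products, Ann. of Math. (2) 118 (1983), 277--313.

\bibitem{shalom} Y. Shalom, Bounded generation and Kazhdan's property (T), Publ. Math. Inst. Hautes \'Etudes Sci. 90 (1999), 145--168.

\bibitem{suslin} A. A. Suslin, On the structure of the special linear group over polynomial rings, Math. USSR-Izv. 11 (1977), 221--238.

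\bibitem{st} A. A. Suslin and M. S. Tulenbaev, Stabilization theorem for the Milnor $K_2$-functor, J. Soviet Math. 17 (1981), 1804--1819.

\bibitem{zimmer} R. J. Zimmer, Ergodic theory and semisimple groups, Monogr. Math. 81, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
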